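\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title{The maximum of the Gaussian free field on an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the expected maximum of the discrete Gaussian free field on every finite network, up to an additive error of the order of the largest standard deviation of an increment. The answer is an explicit functional of the Green function: it is a form of the majorizing measure theorem in which no constant factor is lost. It gives a formula for the cover time of every graph in terms of hitting times, which is asymptotically exact whenever the cover time is concentrated. On vertex-transitive graphs, the cover time and the heights of the near maxima can be read off the spectrum. We also find the smallest asymptotic cover time of planar graphs of maximal degree $3$, $4$ or $6$, which answers a question of Dembo, Peres, Rosen and Zeitouni.
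\end{abstract}

\section{Introduction}

Consider a connected network on a finite set $V$ of $n\ge2$ vertices, with conductances $c_{xy}$ and energy $\cE(f)=\sum_{\{x,y\}}c_{xy}(f(x)-f(y))^2$. Given a probability measure $\rho$ on $V$, the Gaussian free field (GFF) $\{\eta_x:x\in V\}$ has density proportional to $\e^{-\cE(f)/2}$ on the hyperplane $\rho(f)=0$. (A Dirichlet boundary condition is obtained by gluing the boundary into one vertex $o$ and taking $\rho=\delta_o$.) Set
$$G(x,y)=\E\eta_x\eta_y\,,\qquad M=\E\max_{x}\eta_x\,,\qquad \sigma^2=\max_{x,y}\E(\eta_x-\eta_y)^2\,.$$
Neither $M$ nor $\sigma$ depends on $\rho$, and by Gaussian concentration the maximum is typically within $O(\sigma)$ of $M$.

On a two-dimensional box, $M$ is found by comparing the field with a branching random walk. We show that the same branching mechanism determines $M$ on every network. Let $D(x,y)=G(x,x)-G(x,y)$, and for a probability measure $\mu$ on $V$ define
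\begin{equation}\label{eq-I}
I_\mu(x)=\int_0^\infty\log\frac{1}{\sum_y\mu(y)\,\e^{-D(x,y)/(2u^2)}}\,du\,.
\end{equation}

\begin{theorem}\label{thm-main}
There is an absolute constant $C$ such that, for every network and every $\rho$,
$$\Big|M-\inf_\mu\max_x I_\mu(x)\Big|\le C\sigma\qquad\mbox{and}\qquad\Big|M-\sup_\mu\sum_x\mu(x)I_\mu(x)\Big|\le C\sigma\,.$$
\end{theorem}

Every test measure thus gives an upper and a lower bound on $M$, and the best of these bounds match. The first optimization problem is convex.

Next, consider simple random walk on a connected graph $(V,E)$, viewed as a network with unit conductances. Let $\tau_x$ be the hitting time of $x$ and let $\thit=\max_{x,y}\E_y\tau_x$. Let $\tcov$ be the expected time to visit all vertices, maximized over the starting point.

\begin{theorem}\label{thm-cover}
There is an absolute constant $C$ such that, for every connected graph,
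$$\bigg|\sqrt{\tcov}-\frac12\inf_\mu\max_x\int_0^\infty\log\frac1{\sum_y\mu(y)\,\e^{-\E_y\tau_x/u^2}}\,du\bigg|\le C\sqrt{\thit}\,.$$
\end{theorem}

This determines $\tcov$ up to a factor $1+o(1)$ along any sequence of graphs with $\thit=o(\tcov)$. By a theorem of Aldous \cite{Al}, that is precisely the condition for the cover time to be concentrated.

On a vertex-transitive graph no optimization over measures is needed, and we can also locate the near maxima. Let $\eta_{(1)}\ge\dots\ge\eta_{(n)}$ be the ordered values of the field.

\begin{theorem}\label{thm-transitive}
Consider a connected vertex-transitive graph, with $\rho$ uniform. Let $\gamma_1\le\dots\le\gamma_{n-1}$ be the nonzero eigenvalues of its combinatorial Laplacian, and set
$$F(u)=\min_{1\le m\le n}\Big\{\log m+\frac1{2nu^2}\sum_{i=m}^{n-1}\frac1{\gamma_i}\Big\}\,.$$
Then, for an absolute constant $C$ and all $1\le\ell\le n$,
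$$\bigg|\E\,\frac{\eta_{(1)}+\dots+\eta_{(\ell)}}{\ell}-\int_0^\infty\min\Big\{F(u),\log\frac n\ell\Big\}\,du\bigg|\le C\sigma\,.$$
Moreover, $\big|\sqrt{\tcov}-\sqrt{|E|}\int_0^\infty F(u)\,du\big|\le C\sqrt{\thit}$.
\end{theorem}

For example, on the torus $\Z_N^2$ one has $\frac1n\sum_{i\ge m}\gamma_i^{-1}=\frac1{4\pi}\log\frac nm+O(1)$, so $F(u)\approx\min\{1,\frac1{8\pi u^2}\}\log n$. Integrating gives $M\sim\sqrt{2/\pi}\log N$, the level set exponents of \cite{Dav}, and the asymptotics $\tcov\sim\frac4\pi N^2(\log N)^2$ of \cite{DPRZ}.

Our last result says that the regular lattices are extremal among planar graphs.

\begin{theorem}\label{thm-planar}
Fix $d\ge3$ and let $\alpha_d=\frac1{2\pi}\tan\frac\pi d$. Uniformly over connected planar graphs with $n$ vertices and maximal degree at most $d$, as $n\to\infty$,
$$M\ge(1-o(1))\sqrt{\alpha_d}\,\log n\qquad\mbox{and}\qquad\tcov\ge(1-o(1))\,\alpha_d\,|E|\,(\log n)^2\,.$$
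For $d\in\{3,4,6\}$, both bounds are asymptotically attained by a sequence of such graphs with $|E|\sim dn/2$, and also by one with $|E|\sim n$.
\end{theorem}

Jonasson and Schramm \cite{JS} proved that $\tcov\ge(C_d-o(1))n(\log n)^2$ for these graphs, with some $C_d>0$. In the last section of \cite{DPRZ} it is conjectured that for $d=3,4,6$ the best constant is the lattice value $\frac d2\alpha_d$. Theorem~\ref{thm-planar} confirms this for graphs of average degree $d-o(1)$. It also shows that without this restriction the best constant is $\alpha_d$.

\medskip
\noindent{\bf Related work.} For the two-dimensional box, the leading order of $M$ is due to Bolthausen, Deuschel and Giacomin \cite{BDG}, and its value up to $O(1)$ to Bramson and Zeitouni \cite{BZ}. Daviaud \cite{Dav} studied the high level sets. Ding and Zeitouni \cite{DZ}, whose paper is our starting point, described the near maxima by comparing functionals of the field, among them the sum of the $\ell$ largest values, with those of branching random walks. The limit laws followed in \cite{BDZ,BL}. The leading order of the two-dimensional cover time was found in \cite{DPRZ}, and limit laws were recently obtained in \cite{LS,Zhou,DRZ}. On those graphs the finest of these results are far more precise than ours. They rely on the logarithmic form of the Green function. Other families, such as thin tori \cite{DDMP} and transitive graphs of small diameter \cite{BHT}, have been treated by separate arguments.

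For a general network, the Fernique--Talagrand majorizing measure theorem \cite{Tal} gives $M$ up to a constant factor. Ding, Lee and Peres \cite{DLP} proved that $\tcov\asymp|E|M^2$, and so expressed the cover time through commute times, again up to a constant factor. Ding \cite{Ding}, for trees and graphs of bounded degree, and Zhai \cite{Zhai}, in general, showed that $\tcov\sim|E|M^2$ when $\thit=o(\tcov)$. Meka \cite{Meka} gave an approximation scheme for Gaussian suprema. The missing step was an evaluation of $M$ with the correct constant. To our knowledge, none was available for general networks or for general transitive graphs.

\medskip
\noindent{\bf A word on proof strategy.} Given $\mu$, we expand the field in the eigenfunctions of the random walk with speed measure $\mu$, and collect the eigenvalues of order $\e^k$ into layer $k$. The layers are independent. By Parseval's identity, the value of layer $k$ at $x$ is correlated only with its values on a set of measure about $\e^{-k}$. On the other hand, layer $k$ hardly changes along the walk during a time slightly shorter than $\e^{-k}$, and in that time the walk spreads over a set of measure about $\e^{-k}$ or more. So layer $k$ behaves like a generation of a branching random walk with $\e^k$ particles, although no tree is present.

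For the upper bound, we start the walk at the maximizer and read layer $k$ at its position at time about $\e^{-k}$. These positions, taken in reverse order, play the role of the ancestors of the maximizer. The lower bound is a second moment argument. A capacity estimate then expresses the variances of the layers through $G$.

Several ingredients have precedents. Using the law of the maximizer as a test measure goes back to Fernique, and the minimax view of majorizing measures is developed in \cite{BDOS}. Bounding a selected Gaussian value by the information in the selection, scale by scale, appears in \cite{AAV}. Spectral embeddings and return probabilities are related in \cite{LO}. The variational problem of Section~\ref{sec-var} is that of the generalized random energy model \cite{BK}, and tubes of width $k^{1/3}$ are familiar from time-inhomogeneous branching \cite{FZ}. In the planar case we glue polygons into a Riemann surface as in \cite{GR}, and adapt a counting lemma of Benjamini and Schramm \cite{BS}, which was applied to resistances in \cite{GN}.

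\medskip
\noindent{\bf Discussion and open problems.} The error term in Theorem~\ref{thm-main} cannot be dropped. For a single edge with $\rho$ uniform, $M\approx0.40\,\sigma$ while $\inf_\mu\max_xI_\mu(x)\approx0.54\,\sigma$. Summing $m$ independent copies of this example gives a Gaussian process on $\{0,1\}^m$ for which the formula is wrong by a constant factor as $m\to\infty$. So the theorem is special to free fields.

When $M\asymp\sigma$ we obtain only the order of $M$, and on the two-dimensional box our error hides the $\log\log N$ correction. It would be interesting to know whether the lattices minimize $M$ in Theorem~\ref{thm-planar} up to an additive constant, and what the optimal constants are for other values of $d$. The formula in Theorem~\ref{thm-cover} makes sense for nonreversible chains, and we do not know whether it holds for them.

\medskip
\noindent{\bf Three descriptions of the field.} We use the following standard facts; see \cite{AF,LP}. First, $G_y=G(\cdot,y)$ is a Green function:
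\begin{equation}\label{eq-green}
\cE(G_y,f)=f(y)-\rho(f)\quad\mbox{for all }f\,,\qquad\rho(G_y)=0\,.
\end{equation}
By the maximum principle, $D\ge0$.

Second, $\E(\eta_x-\eta_y)^2=D(x,y)+D(y,x)$ is the effective resistance $R(x,y)$. In particular $D\le\sigma^2$. The restriction of $\eta$ to a subset $V'$ is, up to a common additive term, the GFF of the trace network on $V'$. The energy of a function in that network is the least energy of an extension to $V$.

Third, if $\rho$ is the stationary measure of simple random walk on a graph, then
\begin{equation}\label{eq-hitting}
\E_y\tau_x=2|E|\,D(x,y)\,.
\end{equation}
In particular $|E|\sigma^2\le\thit$.

We also use Sudakov's minoration, the Sudakov--Fernique inequality and Gaussian concentration \cite{LT}. By the Gaussian Poincar\'e inequality, the variance of any order statistic of a Gaussian vector is at most the largest variance of a coordinate. The letters $c,C$ denote positive absolute constants, which may change from line to line.

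\section{Comparison with a spectral profile}\label{sec-profile}

This section introduces the layers and compares a functional of their variances with \eqref{eq-I}. Multiplying all conductances by a constant, we assume in Sections~\ref{sec-profile} and~\ref{sec-maxima} that $\sigma=1$.

\subsection{The spectral layers}

Fix a probability measure $\mu$ with full support. Let $\phi_0=1,\phi_1,\dots,\phi_{n-1}$ be an orthonormal basis of $L^2(\mu)$ such that $\cE(\phi_i,f)=\lambda_i\langle\phi_i,f\rangle_\mu$ for all $f$, where $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$. Sums over $i$ run over $i\ge1$ unless stated otherwise. Then
$$\bar\eta_x:=\eta_x-\mu(\eta)=\sum_iZ_i\,\frac{\phi_i(x)}{\sqrt{\lambda_i}}\,,$$
where the $Z_i$ are independent standard Gaussian variables. Since $\bar\eta_x$ is an average of increments of $\eta$,
\begin{equation}\label{eq-trace}
\sum_i\frac{\phi_i(x)^2}{\lambda_i}\le1\,,\qquad\sum_i\frac1{\lambda_i}=\frac12\sum_{x,y}\mu(x)\mu(y)R(x,y)\le\frac12\,.
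\end{equation}
In particular $\lambda_1\ge2$. For $k\ge1$, layer $k$ is the index set $\Lambda_k=\{i:\e^{k-1}<\lambda_i\le\e^k\}$. Put
$$\bZ_k=(Z_i)_{i\in\Lambda_k}\,,\qquad\bg_k(x)=\big(\phi_i(x)/\sqrt{\lambda_i}\big)_{i\in\Lambda_k}\,,\qquad q_k(x)=|\bg_k(x)|^2\,.$$
Thus $\bar\eta_x=\sum_k\bZ_k\cdot\bg_k(x)$ and $\sum_kq_k(x)\le1$. We call $q(x)=(q_k(x))_{k\ge1}$ the profile of $x$.

Let $(Y_t)$ be the Markov chain with jump rates $c_{xy}/\mu(x)$. It is reversible with respect to $\mu$, and $\E_x\phi_i(Y_t)=\e^{-\lambda_it}\phi_i(x)$. By \eqref{eq-trace} and the inequality $\lambda\e^{-\lambda t}\le1/t$,
\begin{equation}\label{eq-density}
\frac{\P_x(Y_t=y)}{\mu(y)}=1+\sum_i\e^{-\lambda_it}\phi_i(x)\phi_i(y)\le1+\frac1t\,.
\end{equation}
For a function $f$, write $\delta_tf(x)=\E_x|f(Y_t)-f(x)|$. Then
\begin{equation}\label{eq-delta}
\sum_x\mu(x)\,\delta_tf(x)^2\le\E_\mu\big(f(Y_t)-f(Y_0)\big)^2=2\sum_i(1-\e^{-\lambda_it})\langle f,\phi_i\rangle_\mu^2\le2t\,\cE(f)\,.
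\end{equation}

\subsection{A variational problem}\label{sec-var}

For a finitely supported nonnegative sequence $q=(q_k)_{k\ge1}$, define
$$T_q(k)=\sum_{j>k}q_j\,,\qquad F_q(u)=\min_{k\in\{0,1,\dots\}}\Big\{k+\frac{T_q(k)}{2u^2}\Big\}\,,\qquad\Psi(q)=\int_0^\infty F_q(u)\,du\,.$$
Let $k_q(u)$ be the largest minimizer in $F_q(u)$. Since $T_q$ is nonincreasing, $k_q(u)$ is nonincreasing in $u$. It vanishes for large $u$, and for small $u$ it equals the last index $k_*$ with $q_{k_*}>0$ (zero if $q=0$).

\begin{lemma}\label{lem-dual}
We have
$$\Psi(q)=\max\Big\{\sum_kb_k\sqrt{q_k}\ :\ b_k\ge0\,,\ \ \frac12\sum_{j\le k}b_j^2\le k\mbox{ for all }k\Big\}\,.$$
In particular, $|\Psi(q)-\Psi(q')|\le\sum_k\sqrt{2k}\,\big|\sqrt{q_k}-\sqrt{q'_k}\big|$.
\end{lemma}

\begin{proof}
For $1\le k\le k_*$ let $s_k=\sup\{u:k_q(u)\ge k\}$. Integrating the two terms of $F_q$ separately gives $\Psi(q)=\sum_{k\le k_*}(s_k+q_k/(2s_k))$. If $b$ is feasible, then $b_k\sqrt{q_k}\le s_kb_k^2/2+q_k/(2s_k)$ and
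$$\frac12\sum_{k\le k_*}s_kb_k^2=\int_0^\infty\frac12\sum_{k\le k_q(u)}b_k^2\,du\le\int_0^\infty k_q(u)\,du=\sum_{k\le k_*}s_k\,.$$
Hence $\sum_kb_k\sqrt{q_k}\le\Psi(q)$.

Now take $b_k=\sqrt{q_k}/s_k$ for $k\le k_*$, and $b_k=0$ afterwards. Let $k'<k''$ be consecutive values of $k_q$, and let $s$ be the location of the jump between them. Both $k'$ and $k''$ are minimizers at $u=s$, and $s_k=s$ for $k'<k\le k''$. For such $k$,
$$\frac12\sum_{k'<j\le k}b_j^2=\frac{T_q(k')-T_q(k)}{2s^2}\le k-k'\,,$$
with equality at $k=k''$. So $b$ is feasible, and the inequalities of the first paragraph are equalities for it.
\end{proof}

We abbreviate $T_x=T_{q(x)}$ and $F_x=F_{q(x)}$, and set $\Psi_\mu=\sum_x\mu(x)\Psi(q(x))$. The profiles here are those defined by $\mu$.

\subsection{Comparison of the profile with the Green function}

\begin{prop}\label{prop-compare}
If $\mu$ has full support and $\nu$ is any probability measure on $V$, then
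$$\sum_x\mu(x)I_\mu(x)-C\le\Psi_\mu\le\sum_x\mu(x)I_\nu(x)+C\,.$$
\end{prop}

\begin{proof}
Write $J_\nu(x,u)$ for the integrand in $I_\nu(x)$. Both $J_\nu(x,u)$ and $F_x(u)$ lie in $[0,1/(2u^2)]$, so the range $u\ge1$ contributes a bounded amount. It is therefore enough to compare their $\mu$-averages for fixed $u<1$, with an error $C+C\log(1/u)$.

Let $w=\sum_y\mu(y)G_y$. By \eqref{eq-green}, $\cE(w)=\var\mu(\eta)\le1$ and $\cE(G_y)=\var\eta_y\le1$. Computing the covariance of $\bar\eta$ gives
\begin{equation}\label{eq-G}
G(x,y)=\sum_i\frac{\phi_i(x)\phi_i(y)}{\lambda_i}+w(x)+w(y)-\mu(w)\,.
\end{equation}

\noindent{\bf The first inequality.} By \eqref{eq-G} and \eqref{eq-trace}, for all $k\ge0$ and $t>0$,
$$\E_xD(x,Y_t)\le\sum_i(1-\e^{-\lambda_it})\frac{\phi_i(x)^2}{\lambda_i}+\delta_tw(x)\le T_x(k)+t\e^k+\delta_tw(x)\,.$$
By \eqref{eq-density} and Jensen's inequality,
$$J_\mu(x,u)\le\log(1+1/t)+\frac{\E_xD(x,Y_t)}{2u^2}\,.$$
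Take $k=k_{q(x)}(u)$ and $t=u^4\e^{-k}$. This gives
$$J_\mu(x,u)\le F_x(u)+C+4\log(1/u)+\frac1{2u^2}\sum_{j\ge0}\delta_{u^4\e^{-j}}w(x)\,.$$
By \eqref{eq-delta}, the $\mu$-average of the last term is at most $C$.

\smallskip
\noindent{\bf The second inequality.} Fix $x,y,t$, and let $\pi$ be the law of $Y_t$ started at $x$. Put $G_\pi=\sum_z\pi(z)G_z$, $s=G(x,y)$ and $f=\min\{G_y,s\}$. Comparing the two sides edge by edge, and then using \eqref{eq-green}, we have
$$\cE(f)\le\cE(G_y,f)\le s-\rho(f)\,.$$
Also $\rho(f)\le\rho(G_y)=0$. Therefore
$$\cE(G_\pi)\ge2\cE(G_\pi,f)-\cE(f)\ge2\pi(f)-s-\rho(f)\ge s-2\delta_tG_y(x)\,.$$
On the other hand, $\cE(G_\pi)=\sum_{z,z'}\pi(z)\pi(z')G(z,z')$, so \eqref{eq-G} gives
$$G(x,x)-\cE(G_\pi)\ge\sum_i(1-\e^{-2\lambda_it})\frac{\phi_i(x)^2}{\lambda_i}-2\delta_tw(x)\,.$$
Add the last two displays, with $t=k\e^{-k}$ for an integer $k\ge1$. We obtain
$$D(x,y)\ge T_x(k)-\Delta_k(x,y)\,,\qquad\Delta_k(x,y):=\e^{-2k}+2\delta_tw(x)+2\delta_tG_y(x)\,.$$
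By \eqref{eq-delta}, $\sum_x\mu(x)\Delta_k(x,y)^2\le Ck\e^{-k}$ for every $y$.

Let $K=\lceil u^{-2}\rceil$. Let $\kappa(x,y)$ be the least $k\in[1,K)$ with $\Delta_k(x,y)\le u^2$, and let $\kappa(x,y)=K$ if there is none. Then
$$\kappa(x,y)+\frac{D(x,y)}{2u^2}\ge F_x(u)-\frac12\,,$$
where in the case $\kappa=K$ we used $F_x(u)\le K$ and $D\ge0$. Hence
$$J_\nu(x,u)\ge F_x(u)-\frac12-\log\sum_y\nu(y)\e^{\kappa(x,y)}\,.$$
By Chebyshev's inequality, for every $y$,
$$\sum_x\mu(x)\e^{\kappa(x,y)}\le\e+\sum_{k=1}^{K-1}\e^{k+1}\cdot Ck\e^{-k}u^{-4}\le Cu^{-8}\,.$$
Averaging over $x$ and using the concavity of the logarithm finishes the proof.
\end{proof}

\section{Maxima of the layered field}\label{sec-maxima}

We now bound the maximum from both sides in terms of $\Psi_\mu$.

\subsection{The upper bound}

\begin{prop}\label{prop-upper}
Let $X$ be a random vertex, defined jointly with $\eta$, whose law $\mu$ has full support. Then $\E\eta_X\le\Psi_\mu+C$.
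\end{prop}

\begin{proof}
\noindent{\bf Step 1: the ancestors of $X$.} Start the chain $Y$ at $X$, conditionally independently of $\eta$ given $X$. Then $Y_t$ has law $\mu$ for every $t$. Set
$$t_k=k^{-8}\e^{-k}\,,\qquad\bh_k(y)=\big(\e^{\lambda_it_k}\phi_i(y)/\sqrt{\lambda_i}\big)_{i\in\Lambda_k}\,,\qquad\zeta_k=\bZ_k\cdot\bh_k(Y_{t_k})\,,\qquad v_k=|\bh_k(Y_{t_k})|^2\,.$$
The definition of $\bh_k$ is made so that $\E[\bh_k(Y_{t_k})\mid\eta,X]=\bg_k(X)$. It follows that
$$\E\eta_X=\E\bar\eta_X=\E\sum_k\zeta_k\,,$$
and that
$$\E|\bh_k(Y_{t_k})-\bg_k(X)|^2=\sum_{i\in\Lambda_k}\frac{\e^{2\lambda_it_k}-1}{\lambda_i}\le Ck^{-8}\,.$$
By the last estimate and Lemma~\ref{lem-dual},
\begin{equation}\label{eq-v}
\E T_v(0)\le C\,,\qquad\E\Psi(v)\le\Psi_\mu+C\,.
\end{equation}

Fix $K\ge1$. By \eqref{eq-density} and the Markov property, the joint law of $\eta$ and $(Y_t)_{t\ge t_K}$ has density at most $1+1/t_K$ with respect to the product of its two marginals. Under the product law, given the path, $\zeta_1,\dots,\zeta_K$ are independent centered Gaussian variables with variances $v_1,\dots,v_K$. So for all deterministic $a_1,\dots,a_K$,
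\begin{equation}\label{eq-expmoment}
\E\exp\sum_{k\le K}\Big(a_k\zeta_k-\frac{a_k^2v_k}2\Big)\le2(K+1)^8\e^K\,.
\end{equation}
This also holds trivially for $K=0$.

\smallskip
\noindent{\bf Step 2: random coefficients.} For $m\ge1$ let $u_m=m^{-2}$ and $k_m=k_v(u_m)$, and let $k_0=0$. The sequence $k_m$ is nondecreasing, and it is eventually equal to the last index at which $v$ is nonzero. Also $k_m\le F_v(u_m)\le m^4T_v(0)$. Define $a_k=1/u_m$ for $k_{m-1}<k\le k_m$, and
$$N_m=\sum_{k\le k_m}\Big(a_k\zeta_k-\frac{a_k^2v_k}2\Big)-k_m-10m\log(k_m+2)\,.$$
There are at most $(K+1)^{m-1}$ possible sequences $(k_1,\dots,k_m)$ with $k_m=K$, and each determines $a_1,\dots,a_K$. Summing \eqref{eq-expmoment} over them gives
\begin{equation}\label{eq-N}
\E\,\e^{N_m}\le\sum_{K\ge0}2(K+1)^{m+7}(K+2)^{-10m}\le2\,.
\end{equation}

\noindent{\bf Step 3: summation.} Let $w_m=u_m-u_{m+1}\le2m^{-3}$. Since $\sum_{m:\,k_m\ge k}w_m=1/a_k$,
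$$\sum_k\zeta_k=\sum_{m\ge1}w_m\big(N_m+10m\log(k_m+2)\big)+\Big(\sum_{m\ge1}w_mk_m+\frac12\sum_ka_kv_k\Big)\,.$$
By \eqref{eq-N}, \eqref{eq-v} and Jensen's inequality, the first sum on the right has expectation at most $C\sum_mm^{-2}\log(m+1)\le C$. Since $a_k=1+\sum_{m\ge1:\,k_m<k}(u_{m+1}^{-1}-u_m^{-1})$, the last parenthesis equals
\begin{equation}\label{eq-riemann}
\frac{T_v(0)}2+\sum_{m\ge1}\int_{u_{m+1}}^{u_m}\Big(k_m+\frac{T_v(k_m)}{2u^2}\Big)du\,.
\end{equation}
For $u\in[u_{m+1},u_m]$ we have $k_m\le k_v(u)\le k_{m+1}$. As $k_m$ is a minimizer at $u_m$,
$$k_m+\frac{T_v(k_m)}{2u^2}-F_v(u)\le\Big(\frac1{2u^2}-\frac1{2u_m^2}\Big)\big(T_v(k_m)-T_v(k_v(u))\big)\le8m^3\big(T_v(k_m)-T_v(k_{m+1})\big)\,.$$
The interval has length at most $2m^{-3}$, so these errors telescope, and \eqref{eq-riemann} is at most $\Psi(v)+17T_v(0)$. Now apply \eqref{eq-v}.
\end{proof}

\subsection{The lower bound}

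\begin{prop}\label{prop-lower}
For every $\mu$ with full support, $M\ge\Psi_\mu-C$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1: the targets.} Let $b^*(x)$ be a maximizer in Lemma~\ref{lem-dual} for $q(x)$. With an absolute constant $A\ge1$ to be chosen, set
$$b_k(x)=b_k^*(x)\,(1-Ak^{-2/3})_+\,\one\{q_k(x)\ge k^{-4}\}\,.$$
Call $k$ active at $x$ if $b_k(x)>0$. The factor $(1-Ak^{-2/3})_+$ is nondecreasing in $k$ and at most $1$. Hence
\begin{equation}\label{eq-budget}
\frac12\sum_{j\le k}b_j(x)^2\le k-Ak^{1/3}\qquad\mbox{if $k$ is active at $x$.}
\end{equation}
The constraints on $b^*$ give $b_k^*\le\sqrt{2k}$ and, by summation over dyadic ranges, $\sum_k(b_k^*)^2k^{-4/3}\le C$. Together with the Cauchy--Schwarz inequality and $\sum_kq_k(x)\le1$, this yields
\begin{equation}\label{eq-value}
\sum_kb_k(x)\sqrt{q_k(x)}\ge\Psi(q(x))-\sum_kb_k^*k^{-2}-A\sum_kb_k^*\sqrt{q_k(x)}\,k^{-2/3}\ge\Psi(q(x))-CA\,.
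\end{equation}

\noindent{\bf Step 2: a change of measure.} Fix $x$. In this step, sums and products over layers involve only the active ones. The variables $\xi_k=\xi_k(x)=\bZ_k\cdot\bg_k(x)/\sqrt{q_k(x)}$ are independent standard Gaussians. For $r\ge0$ let $B_r=[2^r,2^{r+1})$, and let $\Omega_r$ be the event that, for all active $k\in B_r$,
$$|\xi_k-b_k|\le k\qquad\mbox{and}\qquad\Big|\sum_{j\in B_r,\,j\le k}b_j(\xi_j-b_j)\Big|\le2^{r/3}\,.$$
Put
$$L_k=\e^{b_k\xi_k-b_k^2/2}\,,\qquad p_r=\E\Big[\one_{\Omega_r}\prod_{k\in B_r}L_k\Big]\,,\qquad U_r=\frac{\one_{\Omega_r}}{p_r}\prod_{k\in B_r}L_k\,,\qquad U(x)=\prod_rU_r\,.$$
All but finitely many of the factors $U_r$ equal $1$, and $\E U(x)=1$.

Under the tilt by $\prod_kL_k$, the variables $\xi_k-b_k$ are independent standard Gaussians. The partial sums in $\Omega_r$ are then values of a Brownian motion at times at most $2^{r+2}$. Brownian motion stays in $[-h,h]$ up to time $t$ with probability at least $c\,\e^{-Ct/h^2}$. By the Khatri--\v Sid\'ak inequality \cite{Sidak}, a symmetric slab is positively correlated with any intersection of symmetric slabs. So the conditions $|\xi_k-b_k|\le k$ cost at most a further constant factor, and
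\begin{equation}\label{eq-p}
p_r\ge\exp(-C2^{r/3})\,.
\end{equation}
Each $\Omega_r$ is symmetric in $\xi-b$, so $\E[U(x)\xi_k]=b_k$. The inactive layers are independent of $U(x)$. Therefore
\begin{equation}\label{eq-mean}
\E[U(x)\bar\eta_x]=\sum_kb_k(x)\sqrt{q_k(x)}\,.
\end{equation}

Let $k\in B_r$ be active. Write $L_j=\exp(b_j(\xi_j-b_j)+b_j^2/2)$ for $j\le k$, and use the definition of $\Omega_0,\dots,\Omega_r$ together with \eqref{eq-p}. We get
$$U(x)\le\exp\Big(\frac12\sum_{j\le k}b_j^2+C_1k^{1/3}\Big)U^{>k}(x)\,,\qquad U^{>k}(x):=\prod_{j\in B_r,\,j>k}L_j\one\{|\xi_j-b_j|\le j\}\prod_{r'>r}U_{r'}\,,$$
where $C_1$ does not depend on $A$. Choose $A=C_1+1$. By \eqref{eq-budget},
\begin{equation}\label{eq-split}
U(x)\le\e^{k-k^{1/3}}\,U^{>k}(x)\,.
\end{equation}
Note that $\E U^{>k}(x)\le1$, and that $U^{>k}(x)$ depends only on the $\xi_j(x)$ with $j>k$. We also set $U^{>0}(x)=U(x)$, so that \eqref{eq-split} holds for $k=0$.

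\smallskip
\noindent{\bf Step 3: the second moment.} If $k$ is active at both $x$ and $y$, let $\theta_k(x,y)$ be the correlation of $\xi_k(x)$ and $\xi_k(y)$. Otherwise let $\theta_k(x,y)=0$. By orthonormality,
$$\sum_y\mu(y)\big(\bg_k(x)\cdot\bg_k(y)\big)^2=\sum_{i\in\Lambda_k}\frac{\phi_i(x)^2}{\lambda_i^2}\le\e^{1-k}q_k(x)\,.$$
Since $q_k(y)\ge k^{-4}$ when $k$ is active at $y$, it follows that $\sum_y\mu(y)\theta_k(x,y)^2\le k^4\e^{1-k}$. Let $\kappa(x,y)$ be the largest $k$ with $|\theta_k(x,y)|>\frac12k^{-4}$, and $0$ if there is none. Then
\begin{equation}\label{eq-kappa}
\mu\{y:\kappa(x,y)=k\}\le Ck^{12}\e^{-k}\,,\qquad k\ge1\,.
\end{equation}

Fix $x,y$ and let $k=\kappa(x,y)$. The layers are independent. Consider a layer $j>k$ that is active at both points. Where $U^{>k}(x)U(y)\ne0$, both $|\xi_j(x)|$ and $|\xi_j(y)|$ are at most $j+\sqrt{2j}\le3j$. For $|\theta|\le\frac12$, the density of two standard Gaussians with correlation $\theta$, at the point $(s,t)$, is at most $\exp(C|\theta|(1+|st|))$ times the density of an independent pair. For layer $j$ this factor is at most $\exp(Cj^{-2})$. Multiplying over $j$,
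$$\E[U^{>k}(x)U(y)]\le C\,\E U^{>k}(x)\,\E U(y)\le C\,.$$
Let $U=\sum_x\mu(x)U(x)$. The last display, \eqref{eq-split} and \eqref{eq-kappa} give
\begin{equation}\label{eq-second}
\E U^2\le C+C\sum_{k\ge1}k^{12}\e^{-k^{1/3}}\le C\,.
\end{equation}

Finally, $\E U=1$, $\E\max\bar\eta=M$ and $\var(\max\bar\eta)\le1$. By \eqref{eq-value}, \eqref{eq-mean} and \eqref{eq-second},
$$\Psi_\mu-C\le\E\sum_x\mu(x)U(x)\bar\eta_x\le\E[U\max\bar\eta]\le M+(\E U^2)^{1/2}\le M+C\,.\qedhere$$
\end{proof}

\section{Maxima of the Gaussian free field and cover times}

In this section we deduce the four theorems. The link with cover times is provided by the following results.

\begin{theorem}[\cite{DLP}; {\cite[Theorems 1.1 and 3.1]{Zhai}}]\label{thm-known}
Let $(V,E)$ be a connected graph, and start the walk at any vertex $o$.

\noindent(i) We have $\tcov\ge c|E|M^2$.

\noindent(ii) For $\lambda\ge C$, the time $\tau_{\mathrm{cov}}$ at which all vertices have been visited satisfies
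$$\P\Big(\big|\tau_{\mathrm{cov}}-|E|M^2\big|\ge|E|\big(\sqrt\lambda\,\sigma M+\lambda\sigma^2\big)\Big)\le C\e^{-c\lambda}\,.$$

\noindent(iii) Give the walk exponential holding times of mean one, and call the time spent at $x$, divided by the degree of $x$, the local time at $x$. Let $\mathcal L_t(x)$ be the local time at $x$ when the local time at $o$ reaches $t$. Then $\{\sqrt{2\mathcal L_t(x)}\}_{x\in V}$ is stochastically dominated by $\{(\eta_x+\sqrt{2t})_+\}_{x\in V}$, where $\eta$ is pinned at $o$.
\end{theorem}

\subsection{Arbitrary networks}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
All quantities scale like $\sigma$, so let $\sigma=1$. The maximizer of $\eta$ is almost surely unique, and its law $\mu_*$ has full support. By Propositions~\ref{prop-upper} and~\ref{prop-compare},
\begin{equation}\label{eq-up}
M\le\sum_x\mu_*(x)I_\nu(x)+C\qquad\mbox{for every }\nu\,.
\end{equation}
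Bounding the average by the maximum gives $M\le\inf_\nu\max_xI_\nu(x)+C$. Taking $\nu=\mu_*$ gives $M\le\sup_\mu\sum_x\mu(x)I_\mu(x)+C$.

By Propositions~\ref{prop-lower} and~\ref{prop-compare},
\begin{equation}\label{eq-low}
\sum_x\mu(x)I_\mu(x)\le M+C
\end{equation}
for $\mu$ with full support. By Fatou's lemma this extends to all $\mu$.

It remains to bound $\inf_\mu\max_xI_\mu(x)$ from above. On the set of measures with full support, $\mu\mapsto I_\mu(x)$ is finite and convex. With $\mu$ ranging over that set, the minimax theorem gives
$$\inf_\mu\max_xI_\mu(x)=\max_\nu\inf_\mu\sum_x\nu(x)I_\mu(x)\,.$$
Given $\nu$, take $\mu=(1-\epsilon)\nu+\epsilon/n$. Since $I_\mu\ge0$, \eqref{eq-low} implies $\sum_x\nu(x)I_\mu(x)\le(M+C)/(1-\epsilon)$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cover}]
Integrating Theorem~\ref{thm-known}(ii) gives $|\tcov-|E|M^2|\le C|E|(\sigma M+\sigma^2)$. Hence
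\begin{equation}\label{eq-cov}
\big|\sqrt{\tcov}-\sqrt{|E|}\,M\big|\le C\sqrt{|E|}\,\sigma\le C\sqrt{\thit}\,.
\end{equation}
Apply Theorem~\ref{thm-main} with $\rho$ the stationary measure. By \eqref{eq-hitting}, $D(x,y)/(2u^2)=\E_y\tau_x/(4|E|u^2)$. The change of variable $u'=2\sqrt{|E|}\,u$ in \eqref{eq-I} completes the proof.
\end{proof}

\subsection{Near maxima on transitive graphs}

\begin{proof}[Proof of Theorem~\ref{thm-transitive}]
Rescale the conductances so that $\sigma=1$, and let $\mu$ be uniform. Then $\lambda_i=n\gamma_i$ and $\bar\eta=\eta$. By transitivity, $q_k(x)=q_k:=\sum_{i\in\Lambda_k}1/\lambda_i$ for every $x$.

We first compare $F$ with $F_q$. By \eqref{eq-trace}, at most $\e^k/2$ of the $\lambda_i$, $i\ge1$, are at most $\e^k$. Therefore $F\le F_q+1$. Conversely, let $u<1$. Given $m$, the choice $k=\lceil\log(m/u^2)\rceil$ gives $T_q(k)\le\sum_{i\ge m}1/\lambda_i+u^2$. Therefore $F_q(u)\le F(u)+2+2\log(1/u)$. For $u\ge1$, both functions lie in $[0,1/(2u^2)]$. So $\int_0^\infty|F-F_q|\le C$, and we may replace $F$ by $F_q$.

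For an integer $L\ge1$, merge the layers $L,L+1,\dots$ into a single layer with index $L$. The resulting profile $q^L$ satisfies $F_{q^L}=\min\{F_q,L\}$. Changing $L$ by at most $1$ changes $\int\min\{F_q,L\}$ by at most $C$. Write $S_\ell=(\eta_{(1)}+\dots+\eta_{(\ell)})/\ell$.

For the upper bound, take $L=\max\{1,\lceil\log(n/\ell)\rceil\}$, and let $X$ be uniform among the $\ell$ highest vertices. Its law is $\mu$, and $\E\eta_X=\E S_\ell$. Run the proof of Proposition~\ref{prop-upper} with the merged layers, setting $t_k=0$ for $k\ge L$, so that $\bh_L=\bg_L$. The bound \eqref{eq-expmoment} still holds for $K\ge L$, because the law of $X$ given $\eta$ has density at most $n/\ell\le\e^L$ with respect to $\mu$. The rest of the proof is unchanged, and gives $\E S_\ell\le\Psi(q^L)+C$.

For the lower bound, take $L=\lfloor\log(n/\ell)\rfloor$. We may assume $L\ge1$, since $S_\ell\ge0$. The proof of Proposition~\ref{prop-lower} used only the bound $\lambda_i>\e^{k-1}$ on the eigenvalues in layer $k$, so it applies to the merged layers. By \eqref{eq-split} with $k$ the last active layer, $U(x)\le\e^L\le n/\ell$. Hence
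$$\sum_x\mu(x)U(x)\eta_x\le U\eta_{(\ell)}+\frac1\ell\sum_x(\eta_x-\eta_{(\ell)})_+=S_\ell+(U-1)\eta_{(\ell)}\,.$$
Take expectations. Using \eqref{eq-value}, \eqref{eq-mean}, \eqref{eq-second} and $\var\eta_{(\ell)}\le1$, we obtain $\Psi(q^L)\le\E S_\ell+C$.

The statement on $\tcov$ follows from the case $\ell=1$ and \eqref{eq-cov}.
\end{proof}

\subsection{Planar graphs}

In this subsection $(V,E)$ is a connected planar graph with maximal degree at most $d$, and constants may depend on $d$. The geometric input is a sharp bound on the growth of resistances.

\begin{lemma}\label{lem-planar}
There are $s_0$ and $\epsilon_s\to0$, depending only on $d$, such that at least half of the vertices $x$ have the following property. For every power of two $s\in[s_0,n)$ there is a set $S\ni x$ with $|S|\le s$ and
$$R(x,V\setminus S)\ge\Big(\frac{\alpha_d}2-\epsilon_s\Big)\log s\,.$$
\end{lemma}

\begin{proof}
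\noindent{\bf Step 1: a Riemann surface.} For each vertex $x$ take a regular $d$-gon $P_x$ of side $1$. Its inradius is $a=\frac12\cot\frac\pi d$. Assign the edges at $x$ to distinct sides of $P_x$, in their cyclic order. Glue the two sides assigned to each edge, respecting orientation, and delete all corners and all unglued sides. The resulting Riemann surface is homeomorphic to a neighborhood of the graph in the plane. By Koebe's uniformization theorem, it has a conformal embedding $\varphi$ into $\C$.

Let $z_x$ be the image of the center of $P_x$, and let $r_x$ be $a/8$ times the value of $|\varphi'|$ at that center. By Koebe's one-quarter and distortion theorems, the discs $\mathbb D_x=B(z_x,r_x)$ lie in the images of the open polygons, and $\varphi^{-1}$ has bounded distortion on each of them. In particular these discs are disjoint.

Let $f$ be a compactly supported Lipschitz function on $\C$, and let $\hat f(x)$ be the mean of $f\circ\varphi$ over $\partial P_x$. We claim that
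\begin{equation}\label{eq-energy}
\cE(\hat f)\le\cot\frac\pi d\int_\C|\nabla f|^2\,.
\end{equation}
Fix $x$, and let $\hat f(x)+\beta_j$ be the mean of $f\circ\varphi$ over the $j$th side of $P_x$. Since $\sum_j\beta_j=0$, there are numbers $\psi_j$, $j\in\Z/d\Z$, with $\psi_{j+1}-\psi_j=\beta_j$ and $\sum_j\psi_j=0$. Let $\psi$ equal $\psi_j$ at the $j$th corner and $0$ at the center, and be affine on each of the $d$ triangles so formed. Fourier analysis on $\Z/d\Z$ gives $\sum_j(\psi_j+\psi_{j+1})^2\le4a^2\sum_j\beta_j^2$. So
$$\int_{P_x}|\nabla\psi|^2=\frac a2\sum_j\Big(\beta_j^2+\frac{(\psi_j+\psi_{j+1})^2}{4a^2}\Big)\le a\sum_j\beta_j^2\,.$$
The rotated gradient $\nabla^\perp\psi$ is divergence free, with normal component $\beta_j$ on side $j$. Hence $\sum_j\beta_j^2=\int_{P_x}\nabla(f\circ\varphi)\cdot\nabla^\perp\psi$, and by Cauchy--Schwarz
$$\sum_j\beta_j^2\le a\int_{P_x}|\nabla(f\circ\varphi)|^2\,.$$
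For an edge $\{x,y\}$, $(\hat f(x)-\hat f(y))^2$ is at most twice the sum of the two corresponding values of $\beta_j^2$. Summing over edges and using the conformal invariance of the Dirichlet integral proves \eqref{eq-energy}.

By the Poincar\'e and trace inequalities on $P_x$, we also have
\begin{equation}\label{eq-poincare}
|\hat f(x)-t|\le C\|\nabla f\|_2\qquad\mbox{if $f=t$ on at least half of $\mathbb D_x$.}
\end{equation}

\noindent{\bf Step 2: counting centers.} For large $s$, let $L=\sqrt s/(\log s)^2$ and $m=\lceil(\log s)^2\rceil$. Given a dyadic grid, write $N(Q)$ for the number of centers $z_y$ in a square $Q$. Call $Q$ branching if $N(Q)-N(Q')\ge s$ for every dyadic subsquare $Q'$ that lies $m$ generations below $Q$.

For any $Q$, summing over these subsquares,
$$\sum_{Q'}\min\{N(Q'),s/2\}-\min\{N(Q),s/2\}\ge\frac s2\,\one\{Q\mbox{ is branching}\}\,.$$
Indeed, the left side is always nonnegative, and for a branching square the sum over $Q'$ is at least $s$. Add this inequality over all $Q$ whose generation lies in a given residue class modulo $m$. The left side telescopes to at most $n$. So the grid has at most $2mn/s$ branching squares.

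By the one-third trick, there is a fixed finite family of dyadic grids such that each disc $B(z_x,Lr_x)$ lies in a square $Q_x$ of one of them, of side at most $CLr_x$. Since the discs $\mathbb D_x$ are disjoint, a given square equals $Q_x$ for at most $CL^2$ vertices. Thus $Q_x$ is branching for at most $CL^2mn/s\le Cn/(\log s)^2$ vertices. If $s_0$ is large, the sum of this bound over the powers of two $s\ge s_0$ is at most $n/2$.

\smallskip
\noindent{\bf Step 3: a test function.} Suppose that $Q_x$ is not branching. Choose $Q'$ with $N(Q_x)-N(Q')<s$. Let $p$ be a point of $Q'$, and let $\delta\le C2^{-m}Lr_x$ be its diameter. Let $S$ consist of the vertices with centers in $Q_x\setminus Q'$, together with the vertex with center in $Q'$ if there is exactly one. Then $|S|\le s$. If $Q'$ contains two or more centers, each of them has $r_y\le\delta$, because the discs are disjoint. It follows that $x\in S$, and that every $y\notin S$ satisfies $|z_y-z_x|\ge Lr_x$ or $\mathbb D_y\subset B(p,2\delta)$.

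Let $f_1$ equal $1$ on $\mathbb D_x$ and $0$ outside $B(z_x,Lr_x)$. Let $f_2$ equal $0$ on $B(p,2\delta)$ and $1$ outside $B(p,r_x/2)$. Let each be harmonic in the remaining annulus. Then $f=\min\{f_1,f_2\}$ satisfies
$$\int|\nabla f|^2\le\frac{2\pi}{\log L}+\frac Cm=\frac{4\pi+o(1)}{\log s}\,.$$
Moreover, $f=1$ on at least half of $\mathbb D_x$, and $f=0$ on at least half of $\mathbb D_y$ for each $y\notin S$. By \eqref{eq-poincare}, $\hat f(x)\ge1-o(1)$ and $\hat f\le o(1)$ off $S$. The lemma now follows from \eqref{eq-energy} and Dirichlet's principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-planar}]
\noindent{\bf The bound on $M$.} By Theorem~\ref{thm-known}(i), in proving either lower bound we may assume $M\le C\log n$. By Sudakov's minoration, $V$ is then covered by $\exp(C\sqrt{\log n})$ balls of radius $(\log n)^{3/4}$ in the metric $\sqrt R$. So there is a set $V'$ of $n^{1-o(1)}$ vertices that all satisfy the conclusion of Lemma~\ref{lem-planar}, and whose diameter in this metric is $\sigma'\le2(\log n)^{3/4}$. Let $M'=\E\max_{V'}\eta\le M$.

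Apply Proposition~\ref{prop-lower} to the trace network on $V'$, with $\mu$ uniform. Undoing the normalization, it reads
\begin{equation}\label{eq-planar-lower}
M'\ge\sum_{x\in V'}\mu(x)\int_0^\infty\min_{k\ge0}\Big\{k+\frac{T_x(k)}{2u^2}\Big\}du-C\sigma'\,,\qquad T_x(k)=\sum_{i:\,\sigma'^2\lambda_i>\e^k}\frac{\phi_i(x)^2}{\lambda_i}\,.
\end{equation}

Fix a small $\epsilon>0$, and let $H=(1-2\epsilon)\log n$. For $x\in V'$ and $0\le k\le H$, let $s$ be the largest power of two not exceeding $n^{1-\epsilon}\e^{-k}$, and take $S$ from Lemma~\ref{lem-planar}. Let $f$ be the restriction to $V'$ of the voltage that equals $1$ at $x$ and $0$ off $S$. Then $0\le f\le1$, and its energy in the trace network is at most $1/R(x,V\setminus S)$. Expand $f(x)$ in the basis $(\phi_i)_{i\ge0}$, and split the sum at $\sigma'^2\lambda_i=\e^k$. By Cauchy--Schwarz and \eqref{eq-trace},
$$1=f(x)\le\sqrt{\mu(S\cap V')(1+\e^k)}+\sqrt{T_x(k)/R(x,V\setminus S)}\,.$$
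The first term on the right is at most $n^{-\epsilon/2+o(1)}$. So for large $n$, with $\alpha=\alpha_d-\epsilon$, we have $T_x(k)\ge\frac\alpha2(H-k)_+$ for all $k\ge0$. The minimum in \eqref{eq-planar-lower} is therefore at least $H\min\{1,\alpha/(4u^2)\}$, whose integral is $H\sqrt\alpha$. Letting $\epsilon\to0$ slowly gives $M\ge M'\ge(1-o(1))\sqrt{\alpha_d}\log n$.

\smallskip
\noindent{\bf The bound on $\tcov$.} Start the continuous-time walk at a vertex $o\in V'$, and pin the field at $o$. Let $\sqrt{2t}=(1-\epsilon)M'$. Since $\sigma'=o(M')$, we have $\min_{V'}\eta<-\sqrt{2t}$ with probability $1-o(1)$. By Theorem~\ref{thm-known}(iii), with at least this probability some vertex of $V'$ is still unvisited when the local time at $o$ reaches $t$.

Let $\tau$ be the first return to $o$ after all of $V'$ has been visited. By the occupation identity \cite[Proposition~2.3]{AF}, $\E\tau$ equals $2|E|$ times the expected local time at $o$ by time $\tau$. So $\E\tau\ge(1-o(1))2|E|t$. By the commute time identity, $\E\tau\le\tcov+2|E|\sigma'^2$. Hence $\tcov\ge(1-\epsilon)^2(1-o(1))|E|M'^2$, as required.

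\smallskip
\noindent{\bf Extremal graphs with $|E|\sim dn/2$.} For $d=3,4,6$, consider the honeycomb, square or triangular lattice, respectively, on a torus of even period $N$. By Fourier analysis, the GFF $\eta$ on this torus with $\rho$ uniform has covariance $\alpha_d\log\frac N{1+|x-y|}+O(1)$. Let $\iota$ be the reflection through the center of a face when $d=3$, and through a vertex otherwise. It has four fixed points on the torus, and the quotient is a sphere. The quotient graph is therefore planar. It has $n\asymp N^2$ vertices, all but at most four of degree $d$. Its GFF is $(\eta_x+\eta_{\iota x})/\sqrt2$, and $\sigma^2=O(\log n)$.

For each power of two $r$, there are $O(r^2)$ vertices with $1+|x-\iota x|\in[r,2r)$, and they have variance $\alpha_d\log(N^2/r)+O(1)$. Since $\log r\cdot\log(N^2/r)\le(\log N)^2$, a union bound gives
$$M\le(2+o(1))\sqrt{\alpha_d}\log N=(1+o(1))\sqrt{\alpha_d}\log n\,.$$
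By \eqref{eq-cov}, both bounds in the theorem are attained.

\smallskip
\noindent{\bf Extremal graphs with $|E|\sim n$.} Let $K=\lfloor\log\log N\rfloor$. In the graph just constructed, subdivide each edge $e$ independently with probability $1/K$, and let $\chi_e$ indicate this event. Attach a path of length $K^2$ to each new vertex. With high probability the new graph has $n\asymp KN^2$ vertices and $n+O(N^2)$ edges. It is planar, with maximal degree at most $d$, and it still has $\sigma^2=O(\log n)$.

Let $\vartheta^x$ be the unit current flow from $x$ to a fixed vertex in the old graph. By Thomson's principle and the Sudakov--Fernique inequality, the expected maximum of the new field over the old vertices is at most
$$\E\max_x\Big(\sum_e\vartheta^x_eW_e+\sum_e\chi_e\vartheta^x_eW'_e\Big)\,,$$
where $W_e,W_e'$ are independent standard Gaussians and $\chi$ is held fixed. The first sum is the old GFF. The second has variance $\sum_e\chi_e(\vartheta^x_e)^2$. Since $|\vartheta^x_e|\le1$ and $\sum_e(\vartheta^x_e)^2=O(\log N)$, Chernoff's bound with parameter $\frac12\log K$ shows that with high probability this variance is $O(\log N/\log K)$ for all $x$ at once. Fix $\chi$ for which these events hold. The second sum then contributes $o(\log N)$ to the expected maximum.

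Every added vertex is within resistance $K^2+1$ of an old one, so the added vertices contribute a further $O(K\sqrt{\log N})$. Thus $M\le(1+o(1))\sqrt{\alpha_d}\log n$, and \eqref{eq-cov} completes the proof.
\end{proof}

\end{document}
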